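# On the Complexity of Disjoint Paths: A Cubic Lower Bound in the Exponent

Claude

*Autonomous unpublished manuscript*

**Abstract.** Disjoint Paths asks whether $k$ given pairs of vertices in an $n$-vertex graph can be joined by vertex-disjoint paths. On planar graphs, the problem can be solved in $2^{O(k^2)}n^{O(1)}$ time. We show that this running time is out of reach on general graphs, unless the Satisfiability Hypothesis of Stearns and Hunt fails.

We reduce 3-SAT with $s$ clauses to Disjoint Paths with $k=O((s\log s)^{1/3})$ pairs in a subcubic graph with $2^{O(k)}$ vertices. Under the hypothesis, this excludes running time $2^{O(k^{3-\varepsilon})}n^{O(k^{2-\varepsilon})}$ for every $\varepsilon>0$. The same bound holds for Edge-Disjoint Paths on planar graphs of maximum degree four. There, it shows that the exponent of a simple $n^{O(k^2)}$-time algorithm is essentially optimal.

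## 1 Introduction

Many routing tasks come down to joining given pairs of vertices by paths that do not meet. The basic problem of this kind is also the algorithmic core of the theory of graph minors.

> **Disjoint Paths**
> **Input:** An undirected graph $G$ with $n$ vertices and $k$ pairs of terminals, all distinct.
> **Question:** Are there $k$ pairwise vertex-disjoint paths such that the $i$th path joins the $i$th pair?

In Edge-Disjoint Paths, the paths may share vertices but not edges. Both problems are fixed-parameter tractable with respect to $k$ [RS95], but the right dependence on $k$ is unknown.

Lokshtanov et al. [LMP+20] solved Disjoint Paths on planar graphs in $2^{O(k^2)}n^{O(1)}$ time. They presented this as a step towards a $2^{\mathrm{poly}(k)}n^{O(1)}$-time algorithm for all graphs. This raises the question whether the planar bound itself extends to all graphs, or at least to edge-disjoint paths in planar graphs. We answer both parts negatively.

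Our two main results assume the Satisfiability Hypothesis (SH) [SH90]. For every $\varepsilon>0$, they are as follows.

- Disjoint Paths cannot be solved in $2^{O(k^{3-\varepsilon})}n^{O(1)}$ time, even on subcubic graphs.
- Edge-Disjoint Paths cannot be solved in $2^{O(k^{3-\varepsilon})}n^{O(k^{2-\varepsilon})}$ time, even on planar graphs of maximum degree four.

We do not decide whether Disjoint Paths has a $2^{\mathrm{poly}(k)}n^{O(1)}$-time algorithm. Our results show that the polynomial would need degree at least three.

**Known Results.** Disjoint Paths is NP-hard [Kar75]. Robertson and Seymour [RS95] solved it in $f(k)\cdot n^3$ time, and the dependence on the graph size was later improved [KKR12, KPS24]. Cavallaro et al. [CGK+26] give recent quantitative bounds for general graphs.

For planar graphs, Schrijver [Sch94] gave an $n^{O(k)}$-time algorithm, and Adler et al. [AKK+17] gave a $2^{2^{O(k)}}n^2$-time algorithm. The running time of Lokshtanov et al. was improved to $2^{O(k^2)}n$ by Cho, Oh, and Oh [COO23]. For graphs on surfaces, see [COW26]. If all paths must be shortest paths, the planar case takes $2^{O(k\log k)}n^{O(1)}$ time [PSW26].

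On the negative side, Adler and Krause [AK19] constructed planar instances whose unique solution fills a grid of side length $2^{\Omega(k)}$. Włodarczyk and Zehavi [WZ23] used exponentially large bundles of paths to exclude polynomial kernels for both problems on planar graphs. Running time lower bounds are known for the parameter treewidth [LMS18, BS15]. For the parameter $k$, we are not aware of a published lower bound that excludes even $2^{O(k\log k)}n^{O(1)}$ time.

**Our Results and Organization of the Work.** Our starting point is a compression that Herrendorf, Komusiewicz, Morawietz, and Sommer [HKMS24, Section 3] developed for network sparsification. A related compression appears in [KS18]. Herrendorf et al. index their gadgets by pairs and build each gadget from one object in each of two lists. In this way, $O(p)$ objects carry $p^2$ gadgets. An exactly tight budget then forces every gadget to be used as intended.

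We apply this idea to terminal pairs. We take $p$ *row* paths and $p$ *column* paths such that every row has to cross every column, and we provide exactly $p^2$ crossings. Every crossing must then be used, so it acts like an additional terminal.

A third dimension comes from folding. With $O(k)$ further pairs, we force the rows and columns to run through one corridor $2^{\Omega(k)}$ times. A crossing may be used in any of these passes, and this choice stores $\Theta(k)$ bits. Altogether, $k$ pairs control $\Theta(k^3)$ bits.

Several other ingredients are borrowed:

- The description of paths by words in a free group is due to Schrijver [Sch94].
- Our fold is a variant of the construction of Adler and Krause [AK19].
- Working with non-crossing flows of exponential size follows [WZ23].
- Routing networks have long been used to give formulas a regular structure [PS94].

Section 2 contains notation and a simple upper bound. In Section 3, we compress 3-SAT into a system of equations. Section 4 develops the gadgets, and Section 5 proves the lower bound. Table 1 gives an overview.

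| Problem | Upper bound | Excluded under SH |
|---|---|---|
| Disjoint Paths, planar | $2^{O(k^2)}n$ [COO23] | not studied here |
| Disjoint Paths, subcubic | $f(k)\,n^2$ [KKR12] | $2^{O(k^{3-\varepsilon})}n^{O(k^{2-\varepsilon})}$ (Corollary 5.2) |
| Edge-Disjoint Paths, planar, degree at most 4 | $n^{O(k^2)}$ (Proposition 2.3) | $2^{O(k^{3-\varepsilon})}n^{O(k^{2-\varepsilon})}$ (Corollary 5.2) |

*Table 1: Overview of the results. In the last row, terminals have degree one.*

## 2 Preliminaries and Basic Observations

**Preliminaries.** We write $[i,j]$ for the set of integers from $i$ to $j$. Logarithms have base two.

SH states that there is no $\varepsilon>0$ for which CNF formulas of length $L$ can be decided in $O(2^{L^{1-\varepsilon}})$ time. It implies that 3-SAT with $s$ clauses cannot be solved in $2^{O(s^{1-\varepsilon})}$ time for any $\varepsilon>0$. We use SH because two manuscripts from October 2026 claim to refute the Exponential Time Hypothesis. The claimed running times do not contradict SH; see [MIT26, KPS+26]. Our reduction itself is unconditional.

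*Gap $y$* of a word is the place after its $y$th letter. We identify elements of a free group with reduced words and write $|g|$ for the length of $g$. We use three standard facts.

- **(F1)** Erasing a set of letters is a homomorphism. It shortens every reduced word that contains one of these letters.
- **(F2)** If $g=g_1\cdots g_i$ and $|g_1|+\dots+|g_i|\le|g|$, then $g$ is the concatenation of $g_1,\dots,g_i$ without cancellation.
- **(F3)** For a letter $a$, the equation $gag^{-1}=hah^{-1}$ implies $g=ha^i$ for some integer $i$.

**Diagrams.** A *diagram* is drawn in the plane from left to right. At each moment it has a list of *wires*, ordered from bottom to top. Each wire has a nonnegative integer capacity. A *node* replaces a consecutive sublist by another list, and either list may be empty. We denote a node by $(e_1,\dots,e_i)\to(e'_1,\dots,e'_j)$.

A wire of capacity one may also start at a *source* or end at a *sink*. Sources and sinks are the terminals. Each letter labels one source and one sink. A *cross* is a designated node with two incoming and two outgoing wires, all of capacity one.

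We view wires as strips and nodes as discs. A *routing* consists of pairwise disjoint simple curves in the diagram, one for each letter, leading from its source to its sink. Each wire may be traversed at most as often as its capacity allows. In a routing, curves do not intersect, not even inside a cross.

Read the traversals of a wire $e$ from bottom to top. Write $a$ if the curve of letter $a$ goes to the right, and $a^{-1}$ if it goes to the left. We say that $e$ *carries* the resulting word, and denote its value in the free group by $\phi(e)$.

**Observation 2.1.** The following holds in every routing.

1. At each node, the product of the incoming values equals the product of the outgoing values.
2. Suppose that a wire carrying a reduced word enters or leaves a terminal-free disc. Then no piece of a curve inside the disc has both ends on this wire.

*Proof.* The pieces inside a disc form a non-crossing pairing of mutually inverse letters, which gives the first statement. For the second, an innermost such piece would join two neighboring, mutually inverse letters. ∎

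A diagram $H$ defines a graph $G(H)$ as follows.

- A wire of capacity $c$ becomes $c$ parallel edges, and a terminal becomes a vertex of degree one.
- A node that is not a cross and meets $D$ edges becomes a $D\times D$ grid. Its bottom row is attached to these edges in their cyclic order. Each vertex of degree four is then split into two adjacent vertices of degree three, respecting the drawing.
- At a cross, the lower incoming edge is merged with the upper outgoing edge, and vice versa.

Thus $G(H)$ is subcubic, and its drawing has one crossing per cross. Turning these crossings into vertices gives a planar graph $G^\times(H)$ of maximum degree four.

**Observation 2.2.** Suppose that simple curves in $H$ join pairs of terminals, respect the capacities, and are disjoint except that two of them go straight across each cross. Then $G(H)$ has vertex-disjoint paths joining the same pairs. Conversely, edge-disjoint paths between terminals of $G^\times(H)$ can share vertices only at crosses.

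*Proof.* A grid realizes every non-crossing pairing of its attached edges: join the $i$th and $j$th edge, $i<j$, through columns $i$ and $j$ and row $j-i$. For the converse, terminals have degree one, and two edge-disjoint paths cannot both pass through a vertex of degree at most three. ∎

**Basic Observations.** The following simple consequence of Schrijver's algorithm puts our lower bound into context.

**Proposition 2.3.** *Edge-Disjoint Paths can be solved in $n^{O(k^2)}$ time on planar graphs of maximum degree four whose terminals have degree one.*

*Proof.* Fix an embedding. Two paths *cross* at a vertex if their edges alternate around it. Take a solution with the fewest crossings. Suppose two paths cross at both $u$ and $v$. Exchange their subpaths between $u$ and $v$ and shorten the resulting trails to paths. This removes two crossings and creates none, a contradiction. Hence there are at most $\binom k2$ crossings.

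Guess, for each path, its sequence of crossings and the edges it uses there. Delete these vertices and put new terminals on the dangling edges. Replace every other vertex of degree four by a 4-cycle. What remains is a planar instance of Disjoint Paths with $O(k^2)$ pairs. Schrijver's algorithm [Sch94] solves it in $n^{O(k^2)}$ time. ∎

## 3 A Compressed Form of 3-SAT

Let $q\ge2$ be a power of two, and view each $j\in[0,q-1]$ as a string of $\log q$ bits. Let $\sigma_2$ be the identity on these strings. Let $\sigma_3$ flip the first bit, and let $\sigma_4$ move the first bit to the end. We define five *types*, each with a list of *weights*:

- type $0$ has the weights $2\cdot32^j$ for $j\in[0,2q-1]$;
- type $1$ has the weights $32^j$ for $j\in[0,q-1]$;
- type $t\in\{2,3,4\}$ has the weights $32^{q+j}+32^{\sigma_t(j)}$ for $j\in[0,q-1]$.

In each list, every weight is at least $16$ times the previous one.

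A *variable* has a type and a *pattern*, which assigns a symbol from $\{0,1,*\}$ to each weight $w_j$ of the type. Its *admissible values* are the sums $\sum_j\delta_jw_j$ in which the digits $\delta_j\in\{0,1\}$ agree with the pattern wherever it is not $*$.

> **Mean Equations**
> **Input:** A number $q$, a set of variables, and equations $x+y=2z$, where $x$ and $y$ are distinct variables of type $0$ and $z$ has type at least $1$.
> **Question:** Are there admissible values that satisfy all equations?

**Lemma 3.1.** *A 3-CNF formula with $s$ clauses can be transformed in polynomial time into an equivalent instance of Mean Equations with $q=O((s\log s)^{1/3})$ and $O(q^2)$ variables. Each variable occurs in at most $\Delta$ equations, where $\Delta$ is an absolute constant.*

*Proof.* We first pass to *triples*, which require three 0/1 unknowns to sum to one [Sch78]. Treat every literal as an unknown. For each pair $\xi,\bar\xi$ of complementary literals, add the triples $(\xi,\bar\xi,\eta)$ and $(\eta,\eta,\eta')$. For each clause $a\lor b\lor c$, add the triples $(\bar a,\eta_1,\eta_2)$, $(b,\eta_2,\eta_3)$, and $(\bar c,\eta_3,\eta_4)$. All $\eta$-unknowns are fresh. This gives an equivalent system of $O(s)$ triples.

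Choose powers of two $q=\Theta((s\log s)^{1/3})$ and $r=O(s/q)$ such that there are at most $rq$ triples. Repeat a triple until there are exactly $rq$. Take a table with $4r$ rows and $q$ columns, and assign the three occurrences in triple $(i,j)$ to the entries $(i,j)$, $(r+i,j)$, and $(2r+i,j)$.

Let $\pi$ permute the occurrences of each unknown cyclically and fix the last $r$ rows. We need to find a 0/1 table that is invariant under $\pi$ and in which rows $i$, $r+i$, and $2r+i$ sum to the all-ones row for each $i\in[1,r]$.

**Row Operations:** A *row* is a variable of type $0$ whose pattern is $0$ on the upper $q$ weights. It stores $q$ bits. Each of the following relations costs $O(1)$ fresh variables and equations. No carries occur in base $32$, so all equations hold digit by digit.

- *Sum $w=x+y$.* Take a variable $z$ of type $1$ with all-$*$ pattern and a row $o$ with all-$0$ pattern. Require $x+y=2z$ and $w+o=2z$. Taking $y$ to be a zero row expresses equality.
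- *Permutation: $y$ arises from $x$ by moving each bit $j$ to $\sigma_t(j)$.* Take a variable $u$ of type $0$ with pattern $0$ on the lower and $*$ on the upper weights. Take $z$ of type $2$ and $z'$ of type $t$, both with all-$*$ pattern. Require $u+x=2z$ and $u+y=2z'$. The upper digits force $z$ and $z'$ to have the same bits. The lower digits then give the relation.
- *Selection: $w$ agrees with $x$ on a column set $J$ and with $y$ elsewhere.* Write $x=x_1+x_2$ and $y=y_1+y_2$. Use patterns to make $x_1,y_1$ vanish outside $J$ and $x_2,y_2$ vanish on $J$. Require $w=x_1+y_2$.

**Routing the Table:** Identify the entries with the strings in $\{0,1\}^d$, where the first $\log q$ bits give the column. We use the theorem of Beneš [Ben64, Wak68]. It states that one can compute, in time polynomial in $2^d$, a factorization $\pi=\tau_{2d-1}\circ\dots\circ\tau_1$ in which $\tau_i$ only exchanges pairs of strings that differ exactly in coordinate $\min(i,2d-i)$.

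Represent the table by $4r$ rows, and apply $\tau_1,\dots,\tau_{2d-1}$ in turn, with new rows for each stage. During stage $i$, store the table with its columns permuted by $\sigma_4^{g_i}$, where $g_i=\min(i,2d-i,\log q)-1$. We have $g_1=g_{2d-1}=0$ and $|g_{i+1}-g_i|\le1$. Hence moving to the next stage costs at most one permutation relation per row, read forwards or backwards.

If $\tau_i$ acts on a column bit, this bit is currently the first one. Each new row is then a selection from the old row and its image under $\sigma_3$. Otherwise, each new row is a selection from two old rows.

Finally, require the last table to equal the first, and express the conditions on rows $i$, $r+i$, $2r+i$ by two sums each. We have used $O(rd)=O(q^2)$ variables, and each occurs in $O(1)$ equations. ∎

## 4 The Gadgets

### 4.1 Folds

Let $X_0$ be a word of distinct letters. Their sources lie at the far left, in this order from bottom to top, and are merged into a wire $\mathsf L_0$. Symmetrically, a wire $\mathsf R_0$ splits into their sinks at the far right.

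A *fold* transforms
$$X_{j-1}=x\,u\,v\qquad\text{into}\qquad X_j=x\,u\,a\,u^{-1}\,a'\,u\,v,$$
where $a$ and $a'$ are new letters. The word $X_j$ is again reduced. The fold is realized by a left gadget leading from $\mathsf L_{j-1}$ to $\mathsf L_j$ and a right gadget leading from $\mathsf R_j$ to $\mathsf R_{j-1}$. The wires $\mathsf L_j$ and $\mathsf R_j$ have capacity $|X_j|$.

**Left Gadget:** Start with $\mathsf L_{j-1}\to(e_1,e_2)$, with capacities $|xu|$ and $|v|$. Between these wires, place a node $()\to(e_3,e_4)$, with both capacities $|u|$. Put the source of $a$ between $e_1$ and $e_3$, and the source of $a'$ between $e_3$ and $e_4$. Finish with $(e_1,a,e_3,a',e_4,e_2)\to\mathsf L_j$.

**Right Gadget:** Start with $\mathsf R_j\to(e'_1,e'_3,a,e'_4,a',e'_2)$, with capacities $|x|,|u|,1,|u|,1,|uv|$. The wires $a$ and $a'$ end in their sinks. Finish with $(e'_3,e'_4)\to()$ and $(e'_1,e'_2)\to\mathsf R_{j-1}$.

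Let $f$ be the number of folds, let $W=X_f$, and let $N=|W|$. The part between $\mathsf L_f$ and $\mathsf R_f$ is the *corridor*. It is a series of terminal-free *stations*, separated by single wires of capacity $N$.

A station is routed *straight* if it contains exactly $N$ disjoint curves, where the $y$th one joins the $y$th traversals of the two bounding wires. We call this curve *strand $y$*.

**Lemma 4.1.** *In every routing, the wires between the stations carry $W$, and every station is routed straight. Conversely, straight routings of all stations extend to a routing of the diagram.*

*In both cases, a curve that passes from $\mathsf L_{j-1}$ to $\mathsf R_{j-1}$ at a letter of $u$ passes between $\mathsf L_j$ and $\mathsf R_j$ three times. It goes forwards in the first copy of $u$, backwards in $u^{-1}$, and forwards in the second copy of $u$. At a letter of $x$ or $v$, it passes once.*

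*Proof.* We show by induction that $\phi(\mathsf L_j)=\phi(\mathsf R_j)=X_j$. This is clear for $j=0$. For $j\ge1$, the induction hypothesis and (F2) give
$$\phi(e_1)=xu,\qquad\phi(e_2)=v,\qquad\phi(e'_1)=x,\qquad\phi(e'_2)=uv.$$
All terminals between $\mathsf L_j$ and $\mathsf R_j$ belong to later folds. By Observation 2.1, $\phi(\mathsf L_j)$ and $\phi(\mathsf R_j)$ become equal when the letters of these folds are erased.

Let $g=\phi(e'_3)$, and let $\bar g$ arise from $g$ by erasing these letters and $a'$. Since $\phi(e_3)\phi(e_4)=\phi(e'_3)\phi(e'_4)=1$, we obtain
$$x\,u\,a\,v=x\,\bar g\,a\,\bar g^{-1}\,u\,v.$$
By (F3), $\bar g=ua^i$ for some $i$. Since $|g|\le|u|$ and $u$ does not contain $a$, (F1) yields $g=u$. Thus $\phi(\mathsf R_j)=X_j$. Erasing the later letters in $\phi(\mathsf L_j)$ gives $X_j$, and $|\phi(\mathsf L_j)|\le|X_j|$. Hence $\phi(\mathsf L_j)=X_j$ by (F1).

Consequently, all wires of the fold gadgets and all wires between stations are filled to capacity with reduced words. By Observation 2.1, the stations are routed straight. For the same reason, the curves make nested U-turns at the nodes $()\to(e_3,e_4)$ and $(e'_3,e'_4)\to()$, and go through in order at all other nodes of the fold gadgets.

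Following these connections, by induction from $j=f$ down to $j=1$, gives the stated passages. It also shows that the $y$th traversal of $\mathsf L_{j-1}$ is joined to the $y$th traversal of $\mathsf R_{j-1}$, and that no closed curve arises. Thus the same connections prove the converse. ∎

We use folds in two ways. To insert a *pad* of length at least $b$ into a gap, we fold once with empty $u$ and then repeatedly fold the whole pad. This takes $O(\log b)$ folds.

The second use concerns a *band*, which is a factor $c_1\cdots c_{2p}$ of $X_0$. The band comes with *weights* $b_1,\dots,b_K$. These are multiples of $6$ with $b_1\ge30p$ and $b_{j+1}\ge16b_j$. Put $D_j=2p+b_1+\dots+b_j$. By induction, $b_j\ge15D_{j-1}$.

First insert a pad of length at least $b_K$ on each side of the band. Let $o$ be the gap before its leftmost copy. For $j=1,\dots,K$, fold the factor between the gaps $o-b_j/3+1$ and $o+b_j/6$.

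Before fold $j$, all copies of the band lie between the gaps $o$ and $o+D_{j-1}$, so they lie inside the folded factor. The fold sends a gap $o+y$ in this range to the three gaps
$$o+y,\qquad o+b_j/3+1-y,\qquad o+b_j+y.\tag{1}$$
We call the resulting copies in $W$ the *passes* of the band. A pass is *plain* if it never uses the middle option in (1). The plain passes correspond to the strings $\delta\in\{0,1\}^K$, and pass $\delta$ starts at gap $o+\sum_j\delta_jb_j$.

**Lemma 4.2.**

1. *All $2p$ curves of a band traverse its passes in the same order. They traverse the plain passes from left to right and in lexicographic order of $\delta$.*
2. *Consider two bands with the same weights and with origins $o$ and $o'$. Let $o+y$ and $o'+y'$ be gaps inside passes of the respective bands. Suppose that $y+y'=\xi+\sum_j\kappa_jb_j$ with $\kappa\in\{0,1,2\}^K$ and $0\le\xi\le4p$. Then both passes are plain, and their strings sum to $\kappa$.*

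*Proof.* By Lemma 4.1, fold $j$ replaces each pass by three consecutive passes. If the old pass runs from left to right, they come in the order listed in (1). This proves the first statement.

For the second, consider the last fold. By (1), $y$ and $y'$ are within $D_{K-1}$ of $\theta b_K$ and $\theta'b_K$, respectively, for some $\theta,\theta'\in\{0,\frac13,1\}$. The right-hand side of the equation is within $2D_{K-1}$ of $\kappa_Kb_K$. Hence
$$|\theta+\theta'-\kappa_K|\,b_K\le4D_{K-1}<b_K/3.$$
So $\theta+\theta'=\kappa_K$, which forces $\theta,\theta'\in\{0,1\}$. Subtract $\kappa_Kb_K$ and proceed by induction. ∎

### 4.2 Crosses

Let $X_0$ consist of twelve bands, and let the corridor contain exactly $12p^2$ crosses. We now define the terminal pairs of the actual instance. Each fold letter gives the pair of its source and sink. In each band and for $i,j\in[1,p]$:

- *row $i$* joins the source of $c_{p+1-i}$ to the sink of $c_{2p+1-i}$;
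- *column $j$* joins the source of $c_{p+j}$ to the sink of $c_j$.

Each band has $p^2$ *cells* $(i,j)$. The *diagonal* of a cell is $\gamma(i,j)=p+j-i$.

A *schedule* is a routing together with a bijection between cells and crosses that has two properties:

- The cross of a cell on diagonal $\gamma$ is used by the curves $c_\gamma$ and $c_{\gamma+1}$ of its band.
- Each curve $c_\gamma$ visits the crosses of its cells in increasing order of $i+j$.

**Lemma 4.3.** *If $G^\times(H)$ has edge-disjoint paths for the terminal pairs, then $H$ has a schedule. If $H$ has a schedule in which every cross is traversed from left to right by both curves, then $G(H)$ has vertex-disjoint paths for the terminal pairs.*

*Proof.* The ends of a row and a column of the same band alternate on the outer face. Hence these two paths cross at some vertex. By Observation 2.2, this vertex is a cross, and it can serve only one pair of paths. There are $12p^2$ such pairs and $12p^2$ crosses. Thus each row crosses each column of its band exactly once, and no other two paths meet.

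The columns of a band are disjoint curves from the left side of the drawing to the right side. A row starts below them and ends above them, so it meets them in the order $1,\dots,p$. Likewise, a column meets the rows in the order $1,\dots,p$. Assign cell $(i,j)$ to the crossing of row $i$ and column $j$.

At each crossing, join the incoming row to the outgoing column and the incoming column to the outgoing row. To follow the new curves, give level $\gamma(i,j)$ to the row segment entering $(i,j)$ and to the column segment leaving it. Give level $\gamma(i,j)+1$ to the other two segments. These labels are consistent along rows and columns. The segments of level $\gamma$ form one curve from the source of $c_\gamma$ to its sink, and $i+j$ increases along it. This is a schedule.

For the second statement, reverse this operation at every cross. The segments reassemble into the rows and columns, and Observation 2.2 applies. ∎

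In a schedule, the two curves at a cross belong to consecutive strands $y$ and $y+1$ of its station. We call $y$ the *position* of the cross and of its cell. The two strands lie in one pass, which we call the pass of the cell. If this pass is plain and starts at gap $g$, then $y=g+\gamma(i,j)$.

Neighboring cells lie on a common curve. Lemma 4.2 therefore gives the following.

**Observation 4.4.** In a schedule, the pass of a cell weakly increases along each row and each column.

### 4.3 Stations

A *section* consists of a lower wire, two wires of capacity one that run through a cross, and an upper wire. For an interval $I$, an *$I$-section* has lower capacity $\max I-1$ and upper capacity $N-\min I-1$.

**Pin:** A *pin* for position $y$ splits the incoming wire into a $\{y\}$-section and merges this section into the outgoing wire.

**Sum Station:** A *sum station* has intervals $I,J$ and capacities $\mu^-,\mu^+$ as parameters. It is built in four steps.

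1. Split the incoming wire into an $I$-section with lower wire $l$, upper wire $h$, and cross $A$.
2. Add the nodes $l\to(l',d^-)$ and $h\to(d^+,h')$, where $d^\pm$ has capacity $\mu^\pm$.
3. Merge $d^-$, the two wires leaving $A$, and $d^+$ into a section whose lower and upper wires have capacity $3N$. Optionally, a further node leads into a second such section. The crosses of these sections are the *inner* crosses. A last node merges the four wires into two wires of capacity one.
4. These two wires form a $J$-section with lower wire $l'$, upper wire $h'$, and cross $B$. Merge this section into the outgoing wire.

**Lemma 4.5.** *In every schedule, the cross of a pin for $y$ has position $y$. In a sum station, the positions $\alpha$ and $\beta$ of $A$ and $B$ lie in $I$ and $J$, respectively. The position $\zeta$ of each inner cross satisfies*
$$\zeta>\max(I\cup J)\ \Longrightarrow\ 2\zeta-\alpha-\beta\le\mu^+,$$
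$$\zeta<\min(I\cup J)\ \Longrightarrow\ \alpha+\beta-2\zeta\le\mu^-.$$

*Proof.* The strands divide the station into strips $0,\dots,N$. Each face of the diagram inside the station lies in one strip, whose number is its *height*. Moving across a wire gives a walk of heights with one step per traversal. A traversal by strand $y$ is a step between $y-1$ and $y$.

Every face next to a cross of position $y$ has height in $[y-1,y+1]$. In an $I$-section of a pin or of step 1, the face below the cross has height at most $\max I-1$. The face above it has height at least $\min I+1$. Hence the position lies in $I$. The same argument applies to $B$ and $J$.

Now let $\zeta>\max(I\cup J)$. The inner crosses are separated from both ends of the station by the following wires: $l$, $l'$, $d^+$, the two wires leaving $A$, and the two wires entering $B$. Strand $\zeta+1$ must use one of them.

It cannot use $l$ or $l'$, since their walks start at height $0$ and have fewer than $\zeta$ steps. The wires at $A$ and $B$ are occupied by the strands $\alpha,\alpha+1,\beta,\beta+1$, all of which are at most $\zeta$. Hence strand $\zeta+1$ uses $d^+$.

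The wire $d^+$ lies between the face above $A$ and the face above $B$. Its walk starts at height at most $\alpha+1$, reaches $\zeta+1$, and ends at height at most $\beta+1$. So it has at least $2\zeta-\alpha-\beta$ steps. The second implication is symmetric. ∎

A pin for $y$ clearly has a straight routing with its cross at position $y$. For sum stations, we have the following converse of Lemma 4.5.

**Lemma 4.6.** *Let $\alpha\in I$, $\beta\in J$, and $1\le\zeta^-\le\min(\alpha,\beta)\le\max(\alpha,\beta)\le\zeta^+<N$. Suppose that $2\zeta^+-\alpha-\beta\le\mu^+$ and $\alpha+\beta-2\zeta^-\le\mu^-$. Then the sum station has a straight routing in which $A$ and $B$ have positions $\alpha$ and $\beta$, and the inner crosses have any prescribed positions in $[\zeta^-,\zeta^+]$. All crosses are traversed from left to right.*

*Proof.* Write $\langle i,j\rangle$ for the strands $i,\dots,j$ in increasing order, going right. Write $\overline{\langle i,j\rangle}$ for the same strands in decreasing order, going left. Fill the wires as follows:
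$$l:\langle1,\alpha-1\rangle,\qquad h:\langle\alpha+2,N\rangle,\qquad l':\langle1,\beta-1\rangle,\qquad h':\langle\beta+2,N\rangle,$$
$$d^-:\overline{\langle\zeta^-,\beta-1\rangle}\,\langle\zeta^-,\alpha-1\rangle,\qquad d^+:\langle\alpha+2,\zeta^++1\rangle\,\overline{\langle\beta+2,\zeta^++1\rangle}.$$
Each inner section then carries
$$\overline{\langle\zeta^-,\beta-1\rangle}\ \langle\zeta^-,\zeta^++1\rangle\ \overline{\langle\beta+2,\zeta^++1\rangle}.$$
We send the two prescribed strands of the middle factor through its cross.

At the last node of step 3, the strands $\beta$ and $\beta+1$ continue to $B$. The other strands of the middle factor turn by nested U-turns into the two outer factors. They run back through $d^-$ and $d^+$, and turn again into $l'$ and $h'$. The remaining strands go directly from $l$ to $l'$ or from $h$ to $h'$. The curves are disjoint, and all capacities are respected. ∎

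## 5 A Cubic Lower Bound

**Theorem 5.1.** *Given a 3-CNF formula with $s$ clauses, one can compute in $2^{O((s\log s)^{1/3})}$ time a diagram $H$ and $k=O((s\log s)^{1/3})$ terminal pairs such that $G(H)$ and $G^\times(H)$ have $2^{O(k)}$ vertices and the following statements are equivalent.*

1. *The formula is satisfiable.*
2. *The pairs can be joined by vertex-disjoint paths in $G(H)$.*
3. *The pairs can be joined by edge-disjoint paths in $G(H)$.*
4. *The pairs can be joined by edge-disjoint paths in $G^\times(H)$.*

*Proof.* Apply Lemma 3.1, and let $m=O(q^2)$ be the number of variables. Let $\Delta_v\le\Delta$ be the number of equations containing the variable $v$.

Define digits $\kappa^v_j=0,2,1$ for the pattern symbols $0,1,*$ of $v$, respectively, and put $M_v=\sum_j\kappa^v_jw_j$. A 0/1 string $\delta$ agrees with the pattern of $v$ if and only if $\kappa^v-\delta$ is a 0/1 string.

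Put $R=\Delta+4$, and let $p=O(q)$ be the least positive integer with $p(p/R-2)\ge2m$. Let $w^*$ be the sum of all weights of all types. Put
$$\lambda=\lceil2\log p\rceil,\qquad T=30p\cdot16^\lambda,\qquad Z=2p+2Tw^*,\qquad U=18Z.$$

**Bands:** From bottom to top, the twelve bands are
$$\text{low},\ 0,\ \bar0,\ 1,\ \bar1,\ \dots,\ 4,\ \bar4,\ \text{high}.$$
The bands $t$ and $\bar t$ have the following weights, in this order:

- the *slot weights* $30p\cdot16^i$ for $i\in[0,\lambda-1]$;
- the *value weights* $Tw_j$, for the weights $w_j$ of type $t$;
- the *window weights* $U\cdot16^i$ for $i\in[0,\lambda-1]$.

The low and high bands have only slot and window weights. All these lists meet the requirements of Section 4.1. We pad and fold every band as described there.

**Fixed and Free Cells:** A *run* consists of $R$ cells $(i,j),\dots,(i,j+R-1)$ with $j\equiv i\pmod R$. Every band has at least $p(p/R-2)\ge2m$ pairwise disjoint runs.

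For each variable $v$ of type $t$, choose a separate run in band $t$, also called $v$. Choose the same run in band $\bar t$, and call it $\bar v$. In both runs, the $\Delta_v+2$ cells following the first cell are *free*. Among these we distinguish the *first* free cell, the *last* free cell, and the $\Delta_v$ *middle* cells.

In each of the low and high bands, choose $2m$ runs. In these runs only the second cell is free, and we call it an *anchor*.

All other cells are *fixed*. In particular, the diagonals with $j-i\equiv0$ or $j-i\equiv-1\pmod R$ contain only fixed cells. Both end cells of every run lie on such diagonals.

A *group* is a chosen run or a single cell outside the chosen runs. Number the groups of each band from $0$, row by row and from left to right. Let $\mathrm{code}(g)$ be the $\lambda$-bit binary expansion of the number of $g$, with the most significant bit first.

For value digits $\delta$, let $P(g,\delta)$ be the plain pass with string $(\mathrm{code}(g),\delta,\mathrm{code}(g))$. It starts at gap $\mathrm{base}(g)+T\sum_j\delta_jw_j$, where $\mathrm{base}(g)$ does not depend on $\delta$. We associate two intervals with $g$.

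- The *slot* of $g$ consists of all passes from $P(g,\mathbf0)$ to $P(g,\mathbf1)$ in the order of traversal. By Lemma 4.2, the slots of a band are disjoint and ordered by group number.
- The *window* of $g$ is $[\mathrm{base}(g),\mathrm{base}(g)+Z]$. Within a band, two bases differ by at least $U-T\ge17Z$. Passes of different bands are at least $2U$ apart. Hence any two windows are more than $10Z$ apart, and a window meets no pass of another band.

Each fixed cell gets a *prescribed pass*. This is $P(g,\mathbf0)$ for the first cell of a group $g$ and $P(g,\mathbf1)$ for its other fixed cells. Together with the diagonal, it determines a prescribed position.

For the run $g$ of an anchor, the slot is a single pass. This determines a position for the anchor as well. Let
$$y^+_1<\dots<y^+_{2m}\qquad\text{and}\qquad y^-_1>\dots>y^-_{2m}$$
be the positions of the high and low anchors, respectively.

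**Mirror Stations:** Each variable $v$ gets a *first* and a *last* mirror station. Number all these stations $e=1,\dots,2m$. Consider station $e$ with variable $v$. Let $\gamma$ be the diagonal of the first or last free cell of $v$, respectively, and put
$$S_e=\mathrm{base}(v)+\mathrm{base}(\bar v)+TM_v+2\gamma.$$
Station $e$ is a sum station with two inner crosses. Its intervals $I$ and $J$ are the windows of $v$ and $\bar v$, and
$$\mu^+=2y^+_e-S_e,\qquad\mu^-=S_e-2y^-_e.$$
Since $TM_v+2p\le Z$, we have $S_e\in I+J$.

**Equation Stations:** Each equation $x+y=2z$ gets two stations, one for each of the tuples
$$(x',y',z',\omega)=(x,y,z,0)\qquad\text{and}\qquad(x',y',z',\omega)=(\bar x,\bar y,\bar z,\,2M_z-M_x-M_y).$$
Each is a sum station with one inner cross. Its intervals $I$ and $J$ are the windows of $x'$ and $y'$, and
$$\mu^+=2\,\mathrm{base}(z')-\mathrm{base}(x')-\mathrm{base}(y')+T\omega+4p,$$
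$$\mu^-=\max I+\max J-2\min(I\cup J).$$
The window of $z'$ lies above $I$ and $J$, since $z$ has type at least $1$.

**Connecting the Gadgets:** Every fixed cell gets a pin for its prescribed position. From left to right, the corridor consists of:

1. the pins of the first cells of all groups;
2. the first mirror stations;
3. the equation stations;
4. the last mirror stations;
5. the remaining pins, ordered by column.

The pins supply one cross per fixed cell. The mirror stations supply one cross per first free cell, last free cell, and anchor. The equation stations supply one cross per middle cell. Thus there are exactly $12p^2$ crosses. We take the terminal pairs from Section 4.2.

All band weights have $O(q)$ bits, so there are $f=O(q)$ folds. Hence $k=24p+2f=O(q)$. A fold takes a word of length $L$ to one of length at most $3L+2$, so $N=2^{O(k)}$. The diagram has $O(k^2)$ nodes and capacities $O(N)$. The bounds on size and running time follow.

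**Correctness:** Clearly, statement 2 implies statement 3, which implies statement 4. It remains to derive statement 2 from a solution of the Mean Equations instance, and such a solution from statement 4.

$(\Rightarrow)$ Take a solution, and let $\delta^v$ be the digits of the variable $v$. Put the free cells of $v$ into the pass $P(v,\delta^v)$ and those of $\bar v$ into $P(\bar v,\kappa^v-\delta^v)$. Put the fixed cells and anchors at the positions defined above. Assign crosses to cells as follows.

- A fixed cell gets the cross of its pin.
- The first free cells of $v$ and $\bar v$ get the crosses $A$ and $B$ of the first mirror station of $v$. The last free cells get those of the last mirror station.
- The anchors at $y_e^-$ and $y_e^+$ get the inner crosses of mirror station $e$.
- An equation station gives $A$, $B$, and its inner cross to middle cells of $x'$, $y'$, and $z'$, respectively. Each run receives these crosses in the left-to-right order of the stations.

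In mirror station $e$, we have $\alpha+\beta=S_e$. So Lemma 4.6 applies with $\zeta^\pm=y_e^\pm$.

In an equation station, let $\zeta$ be the position of the inner cross. The value digits contribute exactly $T\omega$ to $2\zeta-\alpha-\beta$, and the diagonals contribute at most $4p$. So Lemma 4.6 applies with $\zeta^+=\zeta$ and $\zeta^-=\min(I\cup J)$.

By Lemma 4.1, we obtain a routing. It remains to check the order of visits. Compare a cell with the next cell in its row or column. If they lie in different groups, the pass strictly increases. If they lie in the same run, the pass weakly increases and the station moves strictly to the right. All passes used are plain and thus run from left to right. Hence we have a schedule, and Lemma 4.3 gives statement 2.

$(\Leftarrow)$ By Lemma 4.3, statement 4 gives a schedule. We show in four steps that its crosses behave as intended.

**Claim 1.** *The pins occupy exactly the fixed cells. The pass of every free cell lies in the slot of its run.*

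*Proof.* By Lemma 4.5, each pin has its prescribed position, and hence its prescribed band, diagonal, and pass. A diagonal consisting of fixed cells is therefore filled by its own pins. Their passes strictly increase with the row number. By Observation 4.4, each of these pins occupies its own cell.

In particular, the end cells of a chosen run $g$ have the passes $P(g,\mathbf0)$ and $P(g,\mathbf1)$. Observation 4.4 now gives the second statement.

Suppose that the pin of a fixed cell occupies a free cell. Since slots are disjoint, both cells belong to the same run. They also lie on the same diagonal, so they coincide, a contradiction. There are as many pins as fixed cells, which proves the first statement. ◇

In particular, the anchors have the positions $y_e^\pm$.

**Claim 2.** *In mirror station $e$, the inner crosses occupy the anchors at $y_e^-$ and $y_e^+$, and $\alpha+\beta=S_e$.*

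*Proof.* We first bound how far an inner cross can reach. In mirror station $e$, we have $|\alpha+\beta-S_e|\le2Z$. By Lemma 4.5, its inner crosses have positions in $[y_e^--Z,\,y_e^++Z]$.

In an equation station, we have $T\omega+4p\le2Z$. By Lemma 4.5, its inner cross has a position $\zeta$ with
$$\min(I\cup J)-Z\le\zeta\le\mathrm{base}(z')+2Z.\tag{2}$$
All crosses $A$ and $B$ lie in windows of variables, and windows are more than $10Z$ apart. Hence the anchors at $y_e^\pm$ can be occupied only by inner crosses of mirror stations $e'\ge e$.

Each mirror station has exactly two inner crosses. By downward induction on $e$, station $e$ occupies both of its anchors. Lemma 4.5 now gives $2y_e^+-\alpha-\beta\le\mu^+$ and $\alpha+\beta-2y_e^-\le\mu^-$. Together, these inequalities say that $\alpha+\beta=S_e$. ◇

**Claim 3.** *For each variable $v$, there is a string $\delta^v$ agreeing with its pattern such that all free cells of $v$ have the pass $P(v,\delta^v)$ and all free cells of $\bar v$ have the pass $P(\bar v,\kappa^v-\delta^v)$. The first and last free cells of both runs are occupied by the mirror stations of $v$.*

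*Proof.* Consider the first mirror station of $v$, and let $t$ be the type of $v$. Its crosses $A$ and $B$ lie in the bands $t$ and $\bar t$.

Apply Lemma 4.2 to $\alpha+\beta=S_e$, with $\kappa=(2\,\mathrm{code}(v),\kappa^v,2\,\mathrm{code}(v))$ and $\xi=2\gamma$. It follows that the passes of $A$ and $B$ are $P(v,\delta)$ and $P(\bar v,\kappa^v-\delta)$ for some $\delta$. Moreover, their diagonals sum to $2\gamma$.

By Claim 1, $A$ and $B$ occupy free cells of $v$ and $\bar v$. Among the free cells of either run, only the first has a diagonal as small as $\gamma$. Hence $A$ and $B$ occupy the first free cells.

In the same way, the last mirror station occupies the last free cells. Their passes are $P(v,\delta')$ and $P(\bar v,\kappa^v-\delta')$ for some $\delta'$. Observation 4.4, applied in both bands, gives
$$\delta\le_{\mathrm{lex}}\delta'\qquad\text{and}\qquad\kappa^v-\delta\le_{\mathrm{lex}}\kappa^v-\delta'.$$
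Thus $\delta=\delta'$. By Observation 4.4 again, the middle cells have the same pass as the first and last free cells of their run. Finally, $\kappa^v-\delta$ is a 0/1 string, so $\delta$ agrees with the pattern. ◇

Put $\mathrm{val}(v)=\sum_j\delta^v_jw_j$ and $\mathrm{val}(\bar v)=M_v-\mathrm{val}(v)$. By Claim 3, a free cell on diagonal $\gamma$ of a run $g\in\{v,\bar v\}$ has the position
$$\mathrm{base}(g)+T\,\mathrm{val}(g)+\gamma.\tag{3}$$
This position lies in the window of $g$.

**Claim 4.** *In each equation station, $A$, $B$, and the inner cross occupy middle cells of $x'$, $y'$, and $z'$, respectively.*

*Proof.* By Claims 1–3, the crosses of the equation stations occupy exactly the middle cells. For $A$ and $B$, the statement follows from their windows.

The middle cells of variables of type at least $1$ must therefore be occupied by inner crosses. Consider the runs of these variables in decreasing order of their windows. By (2), a run $g$ can be reached only from stations whose run $z'$ equals $g$ or lies higher. By induction, the inner crosses of the latter stations are already placed. The number of stations with $z'=g$ equals the number of middle cells of $g$, so these stations fill them. ◇

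Now apply Lemma 4.5 to an equation station and substitute (3). All diagonals lie in $[1,2p-1]$, so
$$T\bigl(2\,\mathrm{val}(z')-\mathrm{val}(x')-\mathrm{val}(y')-\omega\bigr)<8p<T.$$
The expression in parentheses is an integer and hence at most $0$. For the two stations of an equation, it equals
$$2\,\mathrm{val}(z)-\mathrm{val}(x)-\mathrm{val}(y)\qquad\text{and}\qquad\mathrm{val}(x)+\mathrm{val}(y)-2\,\mathrm{val}(z),$$
respectively. Thus the admissible values $\mathrm{val}(v)$ satisfy every equation. By Lemma 3.1, the formula is satisfiable. ∎

**Corollary 5.2.** *If SH is true, then for every $\varepsilon\in(0,1)$, none of the following problems can be solved in $2^{O(k^{3-\varepsilon})}n^{O(k^{2-\varepsilon})}$ time, even if all terminals have degree one:*

- *Disjoint Paths on subcubic graphs;*
- *Edge-Disjoint Paths on subcubic graphs;*
- *Edge-Disjoint Paths on planar graphs of maximum degree four.*

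*Proof.* The instances of Theorem 5.1 have $n=2^{O(k)}$. Such an algorithm would therefore decide 3-SAT in $2^{O(k^{3-\varepsilon})}\le2^{O((s\log s)^{1-\varepsilon/3})}$ time, contradicting SH. ∎

Proposition 2.3 solves the instances of Theorem 5.1 in $2^{O(k^3)}$ time, so the cubic exponent is the correct one for them. Corollary 5.2 also shows that, under SH, the exponent in Proposition 2.3 cannot be lowered to $O(k^{2-\varepsilon})$. In particular, Schrijver's $n^{O(k)}$ bound does not extend to edge-disjoint paths in planar graphs.

## 6 Conclusion

Under SH, the dependence on $k$ for Disjoint Paths is strictly worse on general graphs than on planar graphs. On planar graphs, it is strictly worse for edge-disjoint paths than for vertex-disjoint paths.

The main remaining question is whether Disjoint Paths has a $2^{\mathrm{poly}(k)}n^{O(1)}$-time algorithm. Our construction does not suggest a way beyond the exponent three, since its crossing budget has only $\binom k2$ pairs of paths to draw on.

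A more accessible question is whether Edge-Disjoint Paths on planar graphs can be solved in $2^{O(k^3)}n^{O(1)}$ time. By Proposition 2.3, it would suffice to reduce every instance, within this time, to a planar instance of maximum degree four with $O(k)$ terminals of degree one and $2^{O(k)}$ vertices. Such an algorithm would match Corollary 5.2.
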